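\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tTh}{\widetilde{\Theta}}
\newcommand{\patrascu}{P\v{a}tra\c{s}cu}

\title{The Limits of Dynamic ``Succincter''}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Li, Liang, Yu and Zhou showed that \patrascu's succinct augmented trees can be made dynamic while keeping constant redundancy and polylogarithmic time. We show that no such dynamization exists in general, not even for a plain array, and that the loss in time can be exponential.

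Our main result is a cell-probe trade-off between the update time of a data structure and the amount of information it keeps about its own history. The trade-off depends only on how well the updates expand small sets of states, and it holds for any query time. As an application, consider a table with $n$ rows, $d$ key columns and one counter per row, where an update adds a number to all rows whose key in a chosen column lies in a given range. The static problem needs no redundancy, and the dynamic problem takes polylogarithmic time with $n/\poly\log n$ bits of redundancy. We prove that for $3\le d\le\log n$, redundancy $r$ forces expected amortized update time
\[
  \tOm\Bigl(\bigl(n/(r+1)\bigr)^{1-2/d}\Bigr).
\]
For $d=\log n$ this is $\tOm(n/(r+1))$, which is optimal for all $r\le n$. To our knowledge, earlier lower bounds for dynamic succinct data structures were either at most logarithmic or inherited from the static problem.

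The bound with $r=0$ also holds for \emph{strongly history-independent} data structures of any size. This separates strong from weak history independence exponentially in the cell-probe model. We further obtain polynomial lower bounds for rectangle updates in the plane and for history-independent renaming in a ternary relation.
\end{abstract}

\section{Introduction}

A data structure is succinct if its size exceeds the information-theoretic minimum only by a lower-order term, called its redundancy~\cite{Jac89}. The classical way to save space is to thin out an index, which gives redundancy about $n/t$ at operation time $t$. For a large class of static problems, \patrascu's ``succincter''~\cite{Pat08} replaced this trade-off by one in which the redundancy falls exponentially in $t$. In particular, logarithmic query time is compatible with almost no redundancy.

Updates were long an obstacle to such bounds. Li, Liang, Yu and Zhou~\cite{LLYZ23a} removed the obstacle for augmented binary trees, which they maintain with three bits of redundancy and polylogarithmic time, given lookup tables. Very small redundancy has since been reached for dynamic dictionaries~\cite{LLYZ24}, ordered sets~\cite{KLZ26} and entropy-coded arrays~\cite{BHKLZ26}. The trees in~\cite{LLYZ23a,KLZ26} are \emph{strongly history-independent}: their encoding is determined by their current content. Kuszmaul, Liang and Zhou~\cite{KLZ26} propose this as a general method, in which one first makes a data structure history-independent and then compresses it.

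How far can this go? Suppose that a problem has a fast static solution with almost no redundancy, and also a fast dynamic solution with $o(n)$ redundancy. Must it have a fast dynamic solution with almost no redundancy? The known lower bounds leave room for a positive answer. Dynamic dictionaries with redundancy $r<n$ need $\Omega(\log(n/r))$ time~\cite{LLYZ23b}, and the bounds derived from this one~\cite{BHKLZ26,Dom26,DAm26} are also at most logarithmic. Polynomial bounds are known~\cite{GM07}, but for problems that are already hard without updates.

In this paper, we show that the answer is negative. There are simple problems for which updates bring back the classical trade-off in full, and for which the first step of the above method is already impossible.

\subsection{Our results}

We measure the \emph{history} kept by a data structure as the entropy of its memory given the object it currently represents. A data structure with redundancy $r$ keeps at most $r$ bits of history on a uniformly random object. A strongly history-independent one keeps none, however large it is. Our main result says that history is needed whenever the updates expand. In this introduction, cells have $\Theta(\log n)$ bits and tildes hide polylogarithmic factors.

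\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
Suppose a problem has $2^N$ states, and a random update has spectral gap $\lambda$ on sets of states of density at most $2^{-u}$. Then a data structure that keeps $h$ bits of history changes $\tOm(\lambda N/(h+u+1))$ cells per update.
\end{theorem}

The theorem allows amortization, Las Vegas randomization, adaptive probes and arbitrarily slow queries. So do all of the following consequences.

\paragraph{Succinct range updates.}
A table has $n$ rows, each with $d$ fixed keys and one counter. A query reads a row. An update adds a number to one counter, or to the counters of all rows whose $j$-th key lies in a given range. Without updates, a plain array is optimal in both space and time. With updates, the textbook solution records them lazily in one tree per column. It takes polylogarithmic time, even with redundancy $n/\log^c n$ for any constant $c$.

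We prove that for $3\le d\le\log n$, redundancy $r$ requires update time $\tOm((n/(r+1))^{1-2/d})$ (Theorem~\ref{thm:succinct}). So with three columns, redundancy $n^{0.99}$ already costs polynomial time. With $d=\log n$ columns, the optimal update time is
\[
  \tTh\bigl(n/(r+1)\bigr)\qquad\text{for all }0\le r\le n.
\]
In particular, with polylogarithmic redundancy, an update must rewrite a $1/\poly\log n$ fraction of the whole memory.

\paragraph{The price of history independence.}
A strongly history-independent data structure for the same problem needs update time $\tOm(n^{1-2/d})$, regardless of its size (Theorem~\ref{thm:shi}). A weakly history-independent one needs only $O(\log n)$. For constant $d$ and one-bit counters, the exponent $1-2/d$ is exactly right as a bound on the number of changed cells (Theorem~\ref{thm:basis}). Polynomial cost therefore begins at three columns.

\paragraph{Rectangle updates in the plane.}
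Two columns are hard as well if an update may select an axis-parallel rectangle. Redundancy $r$ then forces update time $(n/(r+1))^{\Omega(1)}/\poly\log n$, and strong history independence forces $n^{\Omega(1)}$ (Theorem~\ref{thm:plane}). Thus the guarantees of~\cite{LLYZ23a} cannot be extended to lazily updated two-dimensional range trees.

\paragraph{Renaming.}
Consider a set of $n$ triples under insertions, deletions, and the operation that exchanges two values wherever they occur. One level of indirection handles all of these in constant expected time. Under strong history independence, they require $\tOm(n^{1/4})$ time (Theorem~\ref{thm:rename}).

\medskip
Two limitations should be noted. All of our hard problems have updates that affect many entries, and we prove nothing new about rank/select under single-entry updates. Also, for constant $d$ and polynomially large $r$, our upper and lower bounds differ in the exponent.

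\subsection{Technical Contribution}

A data structure without history is a map from states to memory contents that sends neighboring states to nearby strings. A Poincar\'e inequality then limits how much information the map can carry. This is the mechanism by which Khot and Naor~\cite{KN06} showed that quotients of the hypercube by codes embed badly into $\ell_1$. Once there is some history, no such map exists. A single state may have $2^h$ representations, and each individual cell may be independent of the state.

We handle history by following a random sample of the cells through time, and tracking how much the sample knows about the current state. The argument has three parts.
\begin{enumerate}
\item If the sampling rate is somewhat larger than $(h+u)/N$, the sample holds more than $h+u$ bits of information. History can account for only $h$ of them, so the sample confines the state to a set of density $2^{-u}$.
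\item A random update expands this set. If the sample stayed unchanged, it would lose $\Omega(\lambda)$ bits of information about the state.
\item The sample can regain information only when one of its cells changes, and then only $O(\log n)$ bits.
\end{enumerate}
The losses cannot continue forever. Hence the sample changes at rate $\tOm(\lambda)$, and dividing by the sampling rate gives the theorem. The argument is a telescoping sum, which is why amortization does not help the data structure.

Sampling cells is a standard idea in static lower bounds, and Panigrahy, Talwar and Wieder~\cite{PTW10} combined it with expansion of the query space. Here the expanding graph is the graph of states, and queries play no role. Our notion of expansion is a form of the spectral profile~\cite{GMT06}. We verify it by a unique-neighbor argument~\cite{SS96} at all scales, similar to the range detectors of~\cite{GHKPV13}. The resulting bound is a counterpart for updates of the bound of G\'al and Miltersen~\cite{GM07} for queries that form a good code.

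\subsection{An Overview of History Independence}

Naor and Teague~\cite{NT01} defined two notions. A data structure is \emph{weakly} history-independent if the distribution of its memory depends only on its current state. The \emph{strong} notion also protects against an observer who sees the memory several times. When updates are reversible, it is equivalent to the memory being a function of the state and of random bits fixed in advance~\cite{HHMPR05}. We use this as the definition.

Polynomial lower bounds for such representations are known in restricted models, for pointer structures~\cite{Sny77,AO95} and for comparison-based heaps and queues~\cite{BP06}. The last of these separates the two notions in the comparison model. On a RAM, hashing gets around such bounds for many problems~\cite{BG07}. The lower bounds for adapters~\cite{LLYZ23a} and for memoryless assignment~\cite{BKPTW22} count moves of indivisible items. We are not aware of an earlier polynomial separation that allows arbitrary encodings.

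\subsection{Organization}

Section~\ref{sec:main} sets up the model and proves the general trade-off. Section~\ref{sec:range} verifies its hypothesis for range updates. Section~\ref{sec:app} derives the applications. Section~\ref{sec:upper} gives the upper bounds.

\section{The Cost of Forgetting}\label{sec:main}

\subsection{Model}

We work in the cell-probe model~\cite{Yao81}. The memory has $2^w$ cells of $w$ bits, and computation is free. The data structure may read an unlimited random tape at no cost, and its answers are always correct. Our update sequences do not depend on the tape. We bound the number of cells whose content differs before and after an update, which is at most the update time. Logarithms are binary, and $H$ denotes Shannon entropy.

Let $X$ be a set of $2^N$ states, and let $g$ be a random update that acts as a permutation of $X$. For a real function $f$ on $X$, put $(gf)(x)=f(g^{-1}x)$ and $Tf=\E_g[gf]$. We write $\|\cdot\|$ for the Euclidean norm.

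\begin{definition}
Let $u\ge0$ and $0<\lambda\le1$. The random update $g$ is \emph{$(u,\lambda)$-expanding} if $\|Tf\|^2\le(1-\lambda)\|f\|^2$ for every $f$ that is supported on at most $2^{N-u}$ states.
\end{definition}

Consider the following experiment. A random variable $Y$ holds the tape and any fixed part of the input. Given $Y$, the initial state $x_0$ is uniform in $X$, and $g_1,g_2,\ldots$ are independent copies of a random update, also independent of $x_0$. Let $x_\tau=g_\tau x_{\tau-1}$, and let $M_\tau$ be the memory after $\tau$ updates. Note that $x_\tau$ is uniform given $Y$. We use only two facts about the data structure:
\begin{itemize}
\item $M_\tau$ is determined by $Y,x_0,g_1,\ldots,g_\tau$;
\item $x_\tau$ is determined by $Y$ and $M_\tau$.
\end{itemize}
Let $W_\tau$ be the number of cells in which $M_{\tau-1}$ and $M_\tau$ differ.

\begin{theorem}\label{thm:main}
Suppose that the update is $(u,\lambda)$-expanding for every value of $Y$, and that $H(M_\tau\mid x_\tau,Y)\le h$ for all $\tau$. Let $b=4h+u+6$, and assume $b\le N/(4w)$. Then for every $J\ge32N/\lambda$,
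\[
  \frac1J\sum_{\tau=1}^J\E[W_\tau]\;\ge\;\frac{\lambda N}{64\,w\,b\,\bigl(2w+\log(64/\lambda)\bigr)}.
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}

We first show that an expanding update increases the entropy of a concentrated distribution.

\begin{lemma}\label{lem:entropy}
Let $g$ be $(u,\lambda)$-expanding, and let $x$ be independent of $g$ with distribution $P$. Then
\[
  H(gx)-H(x)\;\ge\;\frac\lambda4\cdot\Pr\bigl[P(x)\ge2^{u+2-N}\bigr].
\]
\end{lemma}

\begin{proof}
For a function $f$, and an independent copy $g'$ of $g$, define
\[
  V(f)=\E\|gf-Tf\|^2=\|f\|^2-\|Tf\|^2=\tfrac12\E\|gf-g'f\|^2 .
\]
The distribution of $gx$ is $TP$, and every permutation preserves entropy. Hence $H(gx)-H(x)$ equals the average Kullback--Leibler divergence $\E_g D(gP\,\|\,TP)$. We use the standard inequality $D(P_1\|P_2)\ge\|\sqrt{P_1}-\sqrt{P_2}\|^2$. Since the mean minimizes the expected squared distance,
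\[
  H(gx)-H(x)\;\ge\;\E_g\bigl\|g\sqrt P-\sqrt{TP}\bigr\|^2\;\ge\;V\bigl(\sqrt P\bigr).
\]

Let $f=\max\{\sqrt P-2^{(u-N)/2},\,0\}$. This truncation does not increase the difference between any two values, so the last expression for $V$ gives $V(\sqrt P)\ge V(f)$. The support of $f$ consists of states of probability more than $2^{u-N}$, and there are at most $2^{N-u}$ of them. Thus $V(f)\ge\lambda\|f\|^2$. Finally, $f(y)^2\ge P(y)/4$ for every state $y$ with $P(y)\ge2^{u+2-N}$.
\end{proof}

Set $p=4wb/N\le1$. Choose a set $U$ of cells by including each cell independently with probability $p$, independently of the experiment. The same $U$ is used at all times. Let $z_\tau$ be the content of these cells in $M_\tau$. The next lemma says that the sample usually makes the true state far more likely than a uniform one.

\begin{lemma}\label{lem:sample}
Fix $\tau$, and let $P$ be the conditional distribution of $x_\tau$ given $Y$, $U$ and $z_\tau$. With probability at least $1/2$, we have $P(x_\tau)\ge2^{u+2-N}$.
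\end{lemma}

\begin{proof}
Let $\alpha$ be the probability of the observed value of $z_\tau$ given $Y,U,x_\tau$. Let $\beta$ be its probability given only $Y,U$. By Bayes' rule, $P(x_\tau)=2^{-N}\alpha/\beta$.

The memory determines the sample and is independent of $U$. So $\alpha$ is at least the probability of the observed value of $M_\tau$ given $Y,x_\tau$. The negative logarithm of the latter has expectation $H(M_\tau\mid x_\tau,Y)\le h$. By Markov's inequality, $\alpha\ge2^{-4h}$ with probability at least $3/4$.

To bound $\beta$, fix $Y$ and $M_\tau=M$. Let $M'$ be an independent draw from the distribution of $M_\tau$ given $Y$. Then $\beta$ is the probability that $M'$ agrees with $M$ on $U$. Put $\Delta=N/(4w)$, so that $p\Delta=b$. At most $\sum_{i\le\Delta}2^{2wi}\le2^{1+N/2}$ memory contents differ from $M$ in at most $\Delta$ cells. Each of them has probability at most $2^{-N}$, because it determines the uniform state $x_\tau$. Every other memory content agrees with $M$ on $U$ with probability at most $(1-p)^\Delta\le2^{-b}$. Using $b\le N/2$, we get
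\[
  \E_U[\beta]\;\le\;2^{1-N/2}+2^{-b}\;\le\;3\cdot2^{-b}.
\]
Hence $\beta\le2^{4-b}$ with probability at least $3/4$. When both bounds hold, $\alpha/\beta\ge2^{b-4h-4}=2^{u+2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All entropies in this proof are also conditioned on $Y$ and $U$. Define the potential $\Phi_\tau=H(x_\tau\mid z_\tau)$, which lies in $[0,N]$.

\paragraph{Step 1: An update makes the sample stale.}
Given $Y$, the update $g_\tau$ is independent of $(U,z_{\tau-1},x_{\tau-1})$. Apply Lemma~\ref{lem:entropy} to the conditional distribution of $x_{\tau-1}$ for each value of $(Y,U,z_{\tau-1})$, and take the average. By Lemma~\ref{lem:sample},
\[
  H(x_\tau\mid z_{\tau-1})\;\ge\;\Phi_{\tau-1}+\lambda/8 .
\]
The chain rule gives $H(x_\tau\mid z_{\tau-1})\le\Phi_\tau+H(z_\tau\mid z_{\tau-1})$. Summing over $\tau$, we obtain
\begin{equation}\label{eq:balance}
  \sum_{\tau=1}^JH(z_\tau\mid z_{\tau-1})\;\ge\;\frac{J\lambda}8-N\;\ge\;\frac{3J\lambda}{32}.
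\end{equation}

\paragraph{Step 2: Refreshing it requires changes.}
Given $z_{\tau-1}$, we can describe $z_\tau$ by listing the address and the new content of each changed cell of $U$. Let $\epsilon=\lambda/64$, and give each list of $K$ entries the weight $(1-\epsilon)(\epsilon\,2^{-2w})^K$. These weights sum to $1$. The entropy of a random list is therefore at most the expected negative logarithm of its weight. Since $U$ is independent of the experiment, the expected length of our list is $p\E[W_\tau]$. As $\log\frac1{1-\epsilon}\le2\epsilon$, this gives
\[
  H(z_\tau\mid z_{\tau-1})\;\le\;p\E[W_\tau]\bigl(2w+\log(64/\lambda)\bigr)+\lambda/32 .
\]
Together with \eqref{eq:balance}, the average of $\E[W_\tau]$ is at least $\lambda/\bigl(16p(2w+\log(64/\lambda))\bigr)$. Substituting $p=4wb/N$ completes the proof.
\end{proof}

\section{Range Updates}\label{sec:range}

From now on, $n$ and $q$ are powers of two with $2\le q\le n$, $n$ is sufficiently large, and $w\ge\log n$.

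\begin{definition}
A \emph{$d$-column table} has $n$ rows. Row $i$ holds fixed keys $a_{i,1},\ldots,a_{i,d}\in[n]$ and a counter $x[i]\in\Z_q$. There are three operations:
\begin{itemize}
\item \textsc{Get}$(i)$ returns row $i$.
\item \textsc{Add}$(i,\delta)$ adds $\delta$ to $x[i]$.
\item \textsc{RangeAdd}$(j,I,\delta)$, for an interval $I\subseteq[n]$, adds $\delta$ to $x[i]$ for all $i$ with $a_{i,j}\in I$.
\end{itemize}
The optimal space is $\OPT=n(d\log n+\log q)$ bits.
\end{definition}

We say that a data structure \emph{keeps at most $h$ bits of history} if the following holds. Start from a uniformly random table, and apply random updates chosen independently of the table and of the tape. Then at every time, the entropy of the memory given the current table and the tape is at most $h$.

Amortized bounds below refer to sequences of $\poly(n)$ updates, and they hold for all longer sequences as well. The cost of initialization is not counted.

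\begin{theorem}\label{thm:range}
Let $3\le d\le\log n$. A data structure for $d$-column tables that keeps at most $h$ bits of history changes
\[
  \Omega\left(\frac{(n/(h+1))^{1-2/d}}{w^2\log^3n}\right)
\]
cells per update, amortized and in expectation.
\end{theorem}

\subsection{From Isolation to Expansion}

A \emph{row sampler} is a random set $A\subseteq[n]$ that, with probability $1/2$, is chosen to be a uniformly random singleton. It is \emph{$(k,\gamma)$-isolating} if
\[
  \Pr\bigl[\,|A\cap S|=1\,\bigr]\ge\gamma\qquad\text{for every }S\subseteq[n]\text{ with }|S|\ge k .
\]
A row sampler defines a random update of $X=\Z_q^n$: draw $A$ and a uniform $\delta\in\Z_q$, and add $\delta\one_A$ to the state.

\begin{lemma}\label{lem:isolate}
Let $k\ge1$ be an integer and $n^{-2}\le\gamma\le1$. Run the experiment of Section~\ref{sec:main} with a row sampler that is $(k,\gamma)$-isolating for every value of $Y$. If $H(M_\tau\mid x_\tau,Y)\le k$ for all $\tau$, then the expected amortized number of changed cells is $\Omega\bigl(\gamma n/(kw^2\log n)\bigr)$.
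\end{lemma}

\begin{proof}
We show that the update is $(u,\gamma/2)$-expanding for $u=k\log(nq)$. For $v\in\Z_q^n$, let $\chi_v(x)=q^{-n/2}\exp(2\pi\mathrm{i}\langle v,x\rangle/q)$. These functions form an orthonormal basis. Averaging over $\delta$ gives
\[
  T\chi_v=\Pr\bigl[\langle v,\one_A\rangle=0\text{ in }\Z_q\bigr]\cdot\chi_v .
\]
If $A$ meets the support of $v$ in exactly one row, then $\langle v,\one_A\rangle\ne0$. So the eigenvalue lies in $[0,1-\gamma]$ whenever $v$ has at least $k$ nonzero entries.

Let $f$ be supported on at most a $2^{-u}$ fraction of the states. By the Cauchy--Schwarz inequality, $|\langle f,\chi_v\rangle|^2\le2^{-u}\|f\|^2$ for every $v$. At most $(nq)^{k-1}\le2^{u-1}$ vectors $v$ have fewer than $k$ nonzero entries, so they carry at most half of $\|f\|^2$. Hence $\|Tf\|^2\le(1-\gamma/2)\|f\|^2$.

We now apply Theorem~\ref{thm:main} with $N\ge n$, $b=O(k\log n)$ and $\log(64/\lambda)=O(w)$, which gives the stated bound if $b\le N/(4w)$. Otherwise, the stated bound is $O(1)$. It then holds because an update changes the state, and hence the memory, with probability at least $1/4$.
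\end{proof}

\subsection{Proof of Theorem~\ref{thm:range}}

For a power of two $m\le n$, cut the key range of each column into $m$ equal intervals. We call these $dm$ intervals the \emph{$m$-buckets}. A bucket is \emph{lonely} for a set $S$ of rows if exactly one row of $S$ has its key in that bucket. Let $C=2^{12}$, and let $m(s)$ be the smallest power of two that is at least $Cs(n/s)^{2/d}$.

\begin{lemma}\label{lem:keys}
With probability at least $1/2$ over uniformly random keys, the following holds. Every set of $s\ge1$ rows with $m(s)\le n$ has at least $ds/\log n$ lonely $m(s)$-buckets.
\end{lemma}

\begin{proof}
Fix a set $S$ of $s$ rows, and write $m=m(s)$ and $L=\log n$. Reveal its $ds$ keys one at a time. Call a key a \emph{repeat} if its bucket already contains a revealed key. Whatever was revealed before, this has probability at most $s/m$.

In a bucket with two or more keys, at least half of the keys are repeats. So if fewer than $ds/L$ buckets are lonely, there are more than $ds(1-1/L)/2$ repeats. A union bound over the set of repeats shows that this has probability at most
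\[
  2^{ds}\left(\frac sm\right)^{ds(1-1/L)/2}
  \le\;2^{ds}\,C^{-ds/4}\left(\frac sn\right)^{s(1-1/L)}
  \le\;4^{-ds}\left(\frac{2s}n\right)^{s}.
\]
The last step uses $(n/s)^{1/L}\le2$. There are at most $(en/s)^s$ choices of $S$. Since $d\ge3$, the total failure probability is at most $\sum_{s\ge1}(2e/64)^s<1/2$.
\end{proof}

Call the keys \emph{good} if they satisfy the conclusion of Lemma~\ref{lem:keys}.

\begin{proof}[Proof of Theorem~\ref{thm:range}]
We use the following row sampler. With probability $1/2$, choose a uniformly random row. Otherwise, choose $m$ uniformly from $\{1,2,4,\ldots,n\}$, choose a uniformly random $m$-bucket, and take the rows whose key lies in it. The resulting update is a single \textsc{Add} or \textsc{RangeAdd}, and its arguments do not depend on the table.

Suppose the keys are good, and let $S$ be a set of $s\ge1$ rows. If $m(s)\le n$, then
\[
  \Pr\bigl[\,|A\cap S|=1\,\bigr]\;\ge\;\frac1{2(\log n+1)}\cdot\frac{ds/\log n}{d\,m(s)}\;\ge\;\frac{(s/n)^{2/d}}{8C\log^2n}.
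\]
If $m(s)>n$, then $Cs(n/s)^{2/d}>n$. In this case the singletons alone contribute $s/(2n)\ge(s/n)^{2/d}/(2C)$. So for every $k\le n$, the sampler is $(k,\gamma)$-isolating with $\gamma=(k/n)^{2/d}/(8C\log^2n)$.

Let $Y$ consist of the tape and the keys, and condition on the keys being good. This event has probability at least $1/2$. The conditioning therefore at most doubles $H(M_\tau\mid x_\tau,Y)$, and at most doubles the expected cost. Now apply Lemma~\ref{lem:isolate} with $k=\lceil2h\rceil+1$. If this $k$ exceeds $n$, the bound in the theorem is $O(1)$ and holds trivially.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Succinct Range Updates}

A data structure has redundancy $r$ if it occupies only the first $\OPT+r$ bits of memory between operations. It may use any amount of scratch space during an operation.

\begin{theorem}\label{thm:succinct}
Let $3\le d\le\log n$. A data structure for $d$-column tables with redundancy $r$ has expected amortized update time
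\[
  \Omega\left(\frac{(n/(r+1))^{1-2/d}}{w^2\log^3n}\right),
\]
whatever its query time. For $d=\log n$, this is $\Omega\bigl(n/((r+1)w^2\log^3n)\bigr)$.
\end{theorem}

\begin{proof}
Start from a uniformly random table. Updates permute the tables, so the current table $D$ stays uniform and independent of the tape $R$. The memory $M$ and the tape determine $D$. Hence
\[
  H(M\mid D,R)=H(M\mid R)-H(D\mid R)\le(\OPT+r)-\OPT=r,
\]
and Theorem~\ref{thm:range} applies with $h=r$. For the last statement, note that $n^{2/\log n}=4$.
\end{proof}

\subsection{History Independence}

\begin{theorem}\label{thm:shi}
Let $3\le d\le\log n$. A strongly history-independent data structure for $d$-column tables has expected amortized update time $\Omega(n^{1-2/d}/(w^2\log^3n))$, whatever its size and query time. In contrast, there is a weakly history-independent one with worst-case update time $O(\log n)$, query time $O(d\log n)$ and redundancy $dn\log q$.
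\end{theorem}

\begin{proof}
The memory of a strongly history-independent data structure is a function of the table and the tape. So the lower bound is Theorem~\ref{thm:range} with $h=0$.

For the upper bound, keep a Fenwick tree~\cite{Fen94} $F_j\in\Z_q^n$ for each column $j$. It assigns an offset to every key value, namely a sum of $O(\log n)$ of its entries. Adding $\delta$ to the offsets in an interval changes $O(\log n)$ entries, by amounts that depend only on the update. Each row stores its keys and a base value. Its counter is the base value plus the offsets of its $d$ keys. \textsc{Add} changes a base value, and \textsc{RangeAdd} changes one tree.

Initialize the trees uniformly at random, and set the base values so that the counters are correct. After any fixed sequence of updates, the trees are still uniform. The base values are determined by the trees and the current table. So the distribution of the memory depends only on the current table.
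\end{proof}

\subsection{Rectangle Updates in the Plane}

Now let $d=2$, and view the keys of a row as a point of $[n]^2$. Replace \textsc{RangeAdd} by an operation that adds $\delta$ to all rows whose point lies in a given axis-parallel rectangle.

\begin{theorem}\label{thm:plane}
A data structure for rectangle updates that keeps at most $h$ bits of history has expected amortized update time
\[
  \Omega\left(\frac{(n/(h+1))^{1/42}}{w^2\log^2n}\right).
\]
This applies with $h=r$ to redundancy $r$, and with $h=0$ to strong history independence.
\end{theorem}

For a power of four $m\le n$, partition $[n]^2$ in three ways: into $m$ equal vertical slabs, $m$ equal horizontal slabs, and $m$ equal squares. In this subsection, the $m$-buckets are these $3m$ rectangles, and $m(s)$ is the smallest power of four that is at least $64s(n/s)^{20/21}$. The three partitions are not independent, so we need a different version of Lemma~\ref{lem:keys}.

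\begin{lemma}\label{lem:plane}
With probability $1-o(1)$ over uniformly random points, every set of $s\ge\sqrt n$ rows with $m(s)\le n$ has at least $s/100$ lonely $m(s)$-buckets.
\end{lemma}

\begin{proof}
Fix a set $S$ of $s$ rows. Write $m=m(s)$ and $\rho=m/s$. For large $n$, we have $1\le\rho\le256n^{10/21}\le s$. Reveal the points of $S$ in the order of their row numbers. The \emph{score} of a point is the largest number below whose condition it meets, or $0$ if there is none.
\begin{enumerate}
\item It shares some bucket with an earlier point.
\item Both of its slabs contain earlier points, or it shares its square and one of its slabs with the same earlier point.
\item It shares both of its slabs with the same earlier point.
\end{enumerate}
Given the earlier points, these conditions have probabilities at most
\[
  3/\rho,\qquad \rho^{-2}+2sm^{-3/2}\le3\rho^{-2},\qquad sm^{-2}\le\rho^{-3},
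\]
respectively. So the conditional expectation of $\rho^{\mathrm{score}}$ is at most $10$. By Markov's inequality, the total score $\Sigma$ satisfies
\begin{equation}\label{eq:score}
  \Pr[\Sigma\ge1.05s]\le10^s\rho^{-1.05s}.
\end{equation}

Call $S$ \emph{bad} if it has fewer than $s/100$ lonely buckets. This depends only on the multiset of its points. Fix a bad multiset. By symmetry, its points are revealed in a uniformly random order. At least $0.99s$ of them have a partner, that is, another point of $S$, in each of their three buckets. Take such a point, and fix its three partners.
\begin{itemize}
\item If the two slab partners coincide, the score is $3$ with probability at least $1/2$. Its expectation is at least $3/2$.
\item Suppose they differ, and one of them is also the square partner. That one comes earlier with probability $1/2$, which gives score at least $2$. With probability $1/6$, only the other one comes earlier. The expectation is at least $7/6$.
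\item If the three partners are distinct, some partner comes earlier with probability $3/4$, and both slab partners do with probability $1/3$. The expectation is at least $13/12$.
\end{itemize}
Hence $\E[\Sigma\mid S\text{ bad}]\ge0.99\cdot\frac{13}{12}s=1.0725s$. Since $\Sigma\le3s$, it follows that $\Pr[\Sigma\ge1.05s\mid S\text{ bad}]\ge1/100$. By \eqref{eq:score}, the set $S$ is bad with probability at most $100\cdot10^s\rho^{-1.05s}$.

Finally, $\rho^{1.05}\ge64n/s$. A union bound over all sets gives failure probability at most $\sum_{s\ge\sqrt n}100(10e/64)^s=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let the sampler choose a uniformly random row with probability $1/2$. Otherwise it chooses a uniformly random power of four $m\le n$, and then a uniformly random $m$-bucket. Suppose the points satisfy Lemma~\ref{lem:plane}, and consider a set of $s\ge\sqrt n$ rows. The sampler meets it in exactly one row with probability $\Omega((s/n)^{20/21}/\log n)$. This comes from the lonely buckets if $m(s)\le n$, and from the singletons otherwise.

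Condition on such points as in the proof of Theorem~\ref{thm:range}, and let $k=\max\{\lceil2h\rceil+1,\lceil\sqrt n\rceil\}$. The case $k>n$ is again trivial. Otherwise, Lemma~\ref{lem:isolate} gives $\Omega((n/k)^{1/21}/(w^2\log^2n))$, and $n/k\ge\frac12\sqrt{n/(h+1)}$. The proof of Theorem~\ref{thm:succinct} shows that redundancy $r$ allows $h=r$.
\end{proof}

\subsection{Renaming}

We maintain a set of $O(n)$ triples over $[n]$ under insertions, deletions and membership queries. In addition, \textsc{Swap}$(a,a')$ exchanges the values $a$ and $a'$ in all triples. An array from values to internal identifiers, together with a hash table of internal triples, supports each operation in $O(1)$ expected time.

\begin{theorem}\label{thm:rename}
A strongly history-independent data structure for this problem has expected amortized update time $\Omega(n^{1/4}/(w^2\log n))$, whatever its size and query time.
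\end{theorem}

\begin{proof}
We return to the notation of Section~\ref{sec:range}, with $d=3$ and $q=2$. Fix good keys, and let $m=m(\lfloor n^{1/4}\rfloor)=\Theta(n^{3/4})$. The function $m(s)$ is nondecreasing, and a lonely bucket contains a lonely bucket at every finer scale. So every nonempty set of at most $n^{1/4}$ rows has a lonely $m$-bucket. In particular, no two rows lie in the same three $m$-buckets.

Consider the sampler that chooses a uniformly random row or a uniformly random $m$-bucket, each with probability $1/2$. It meets a nonempty set of at most $n^{1/4}$ rows in exactly one row with probability at least $1/(6m)$. For larger sets, the probability is at least $n^{-3/4}/2$. Thus it is $(1,\Omega(n^{-3/4}))$-isolating.

We encode the counters by parity gadgets in the style of Cai, F\"urer and Immerman~\cite{CFI92}. For each $m$-bucket $B$, create two values $(B,0)$ and $(B,1)$. This uses $6m\le n$ values. If row $i$ lies in the buckets $B_1,B_2,B_3$, store the four triples
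\[
  \bigl((B_1,c_1),(B_2,c_2),(B_3,c_3)\bigr)\qquad\text{with }c_1\oplus c_2\oplus c_3=x[i].
\]
The set of triples and the vector $x$ determine each other. Flipping one counter takes four deletions and four insertions. Flipping all counters in a bucket $B$ takes one \textsc{Swap} of $(B,0)$ and $(B,1)$. So each step of the experiment takes at most eight operations, and the memory is a function of $x$ and the tape. Lemma~\ref{lem:isolate} with $k=1$ completes the proof.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

In this section $w=\Theta(\log n)$. We first record the standard buffering solution. It matches Theorem~\ref{thm:succinct} for $d=\log n$ up to polylogarithmic factors.

\begin{theorem}\label{thm:buffer}
For $d\le\log n$ and every $r\ge0$, a $d$-column table can be maintained on a word RAM with redundancy $r$, polylogarithmic query time, and amortized update time $\tO(1+n/(r+1))$. The same holds for rectangle updates in the plane.
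\end{theorem}

\begin{proof}
Keep the keys and base values in a plain array of $\OPT$ bits. Record range updates in Fenwick trees as in Theorem~\ref{thm:shi}, but start the trees at zero. For rectangles, use a two-dimensional Fenwick tree. Store only the entries that have been touched, in a balanced search tree. An update touches $O(\log^2n)$ entries, so $r$ bits suffice for $\Omega(r/\log^3n)$ updates. When the space is about to run out, add the offsets to all base values in $\tO(n)$ time and clear the search tree. If $r=O(\log^3n)$, simply apply each update by scanning the array.
\end{proof}

Next we show that, for $h=0$ and constant $d$, the exponent in Theorem~\ref{thm:range} is optimal. Like that theorem, the following one counts changed cells. It makes no claim about the number of cells read.

\begin{theorem}\label{thm:basis}
Let $d\ge2$ be a constant and $q=2$. There is a strongly history-independent encoding of $d$-column tables in exactly $\OPT$ bits in which every update changes $\tO(n^{1-2/d})$ bits.
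\end{theorem}

An \emph{even cover} of a hypergraph is a nonempty set of edges that covers every vertex an even number of times. We use the following consequence of the hypergraph Moore bound~\cite{NV08,HKM23}. For every fixed $d\ge2$ there is a constant $c$ such that every $d$-uniform hypergraph with $v\ge c$ vertices and at least $v^{d/2}\log^cv$ edges has an even cover with at most $\log^cv$ edges. Repeated edges are allowed, since two equal edges form an even cover.

\begin{proof}
Fix the keys. Let $\mathcal A$ be the indexed family consisting of the $n$ singletons and the $dn$ prefixes $\{i:a_{i,j}\le a\}$. Every update flips the counters in at most two members of $\mathcal A$. Say that $A$ \emph{crosses} $S$ if $|A\cap S|$ is odd. We will find sets $S_1,\ldots,S_n$ whose indicator vectors form a basis of $\mathbb F_2^n$, such that each $A\in\mathcal A$ crosses $\tO(n^{1-2/d})$ of them. The encoding consists of the keys and the $n$ parities $\sum_{i\in S_k}x[i]$. Flipping the counters in $A$ changes exactly the parities of the sets that $A$ crosses.

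\begin{claim}\label{clm:cross}
For every probability distribution on $\mathcal A$ and every set $I$ of $k\ge1$ rows, some nonempty $S\subseteq I$ is crossed with probability at most $\epsilon_k=k^{-2/d}\poly\log n$.
\end{claim}

\begin{proof}
We may assume that $k$ exceeds a large constant. Discard the rows of $I$ whose singleton has probability more than $2/k$. At least $k/2$ rows remain. Let $m$ be the largest integer with $(dm)^{d/2}\log^c(dm)\le k/2$.

View each prefix as a cut in the key range of its column. Scan the cuts of a column from left to right. Whenever the probability accumulated since the last boundary exceeds $1/m$, make the current cut a boundary. This splits the column into at most $m$ intervals, and the cuts strictly inside any one interval have total probability at most $1/m$.

Each remaining row defines a $d$-uniform edge on the at most $dm$ intervals. So there is an even cover $S$ of $\poly\log n$ rows. A prefix can cross $S$ only if its cut lies strictly inside an interval that contains a key of $S$. A singleton can cross $S$ only if it lies in $S$. The crossing probability is therefore at most $d|S|/m+2|S|/k$.
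\end{proof}

We now use the reweighting method of Chazelle and Welzl~\cite{CW89}, with bases in place of spanning trees. Give every member of $\mathcal A$ weight $1$. For $k=n,n-1,\ldots,1$, suppose that linearly independent sets $S_n,\ldots,S_{k+1}$ have been chosen. By Gaussian elimination, there is a set $I$ of $k$ rows such that no nonzero vector supported on $I$ lies in their span. Choose $S_k\subseteq I$ by Claim~\ref{clm:cross}, applied to the normalized weights. Then double the weight of every member of $\mathcal A$ that crosses $S_k$.

This step multiplies the total weight by at most $1+\epsilon_k$. If $A$ crosses $t$ of the sets, its final weight is $2^t$. Hence
\[
  t\;\le\;\log\bigl((d+1)n\bigr)+\sum_{k=1}^n\log(1+\epsilon_k)\;=\;\tO\bigl(n^{1-2/d}\bigr).\qedhere
\]
\end{proof}

\end{document}
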